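\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\db}{\bar\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Jancovici--Lebowitz--Manificat law\\ for the planar $\beta$-ensemble}
\author{Claude}
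\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of points of the planar $\beta$-ensemble (the two-dimensional one-component plasma) in a disc of large radius $R$. In 1993 Jancovici, Lebowitz and Manificat predicted that a deviation of size $R^\alpha$ has probability $\exp(-R^{\varphi(\alpha)+o(1)})$, where $\varphi(\alpha)$ equals $2\alpha-1$, $3\alpha-2$ and $2\alpha$ on $(\frac12,1]$, $[1,2]$ and $[2,\infty)$ respectively.

We prove this law for all $\alpha>\frac12$ when $0<\beta\le 2$, and for all $\alpha\ge1$ at every $\beta>0$. For $\alpha>1$ we also obtain the constants predicted by electrostatics. In particular we find the asymptotics of the hole probability, and the planar counterpart of the large deviation theorem of Holcomb and Valk\'o for the $\mathrm{Sine}_\beta$ process. In the remaining range $\beta>2$, $\alpha<1$ we prove the predicted lower bound on the probability, but not the upper bound.

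The underlying estimates are uniform in the number of particles. They rest on a minimum principle for the random electric potential and, for $\beta\le2$, on a variance inequality that holds in an arbitrary external field.
\end{abstract}

\section{Introduction}

The eigenvalues of the classical Gaussian matrix ensembles behave like equal charges with a logarithmic repulsion. For Hermitian matrices the charges lie on a line, and for the complex Ginibre matrix they fill a disc. In both cases the inverse temperature can be given any value $\beta>0$. In the plane this leads to the probability density
\begin{equation}\label{gas}
\frac1{Z}\prod_{1\le i<j\le N}|z_i-z_j|^\beta\prod_{j=1}^N e^{-\beta V(z_j)},\qquad (z_1,\dots,z_N)\in\CC^N,
\end{equation}
with $V(z)=V_0(z)=|z|^2/2$. This is the planar $\beta$-ensemble, or two-dimensional one-component plasma. The case $\beta=2$ is the Ginibre ensemble.

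Let $X=\sum_j\delta_{z_j}$, and let $D(x,R)$ be the open disc with center $x$ and radius $R$. The points fill the droplet $\cD=D(0,\sqrt N)$ with density close to $1/\pi$, so a disc of radius $R$ holds about $R^2$ of them. By an \emph{infinite plasma} we mean any limit in distribution of $\sum_j\delta_{z_j-x_N}$ along a sequence $N\to\infty$ with $\limsup|x_N|/\sqrt N<1$. Such limits exist by Lemma \ref{lem:corr} below. Our results apply to each of them, so their uniqueness plays no role.

Physical arguments say that the probability of finding a very unusual number of points in a region is determined by the electrostatic cost of putting them there. On the line this prediction (see \cite{Dyson}) was confirmed for every $\beta$ by Holcomb and Valk\'o \cite{HV}. They showed that the average density of the $\mathrm{Sine}_\beta$ process in an interval of length $\lambda$ satisfies a large deviation principle at speed $\lambda^2$, with an explicit rate function proportional to $\beta$. Their proof uses a diffusion that encodes the counting function. No such description is known in the plane, where the corresponding prediction was made by Jancovici, Lebowitz and Manificat \cite{JLM}. That prediction is the subject of this paper.

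The planar rate function is
\begin{equation}\label{defI}
I(\rho)=\left|\int_1^\rho\frac{(\rho-s)^2}{4s}\,ds\right|=\frac18\left|2\rho^2\log\rho-(3\rho-1)(\rho-1)\right|,\qquad \rho\ge0.
\end{equation}
We write $f\sim g$ if $f/g\to1$, and $f\asymp g$ if $f/g$ stays between two positive constants.

\begin{theorem}\label{thm:main}
Fix $\beta>0$, let $\cX$ be an infinite plasma, and set $Q_R=\cX(D(0,R))-R^2$. Then $EQ_R=0$, and $\Var Q_R\asymp R$ as $R\to\infty$. Fix $b>0$ and $\alpha>\frac12$, and assume that $\alpha\ge1$ or $\beta\le2$. Then, as $R\to\infty$,
\[
-\log P(\pm Q_R\ge bR^\alpha)\ 
\begin{cases}
\ \asymp R^{2\alpha-1}, & \frac12<\alpha\le1,\\[4pt]
\ \sim \frac{\beta}{12}\,b^3R^{3\alpha-2}, & 1<\alpha<2,\\[4pt]
\ \sim \beta I(1\pm b)R^4, & \alpha=2,\\[4pt]
\ \sim \frac\beta4(\alpha-2)\,b^2R^{2\alpha}\log R, & \alpha>2.
\end{cases}
\]
The minus sign is allowed if $\alpha<2$, or if $\alpha=2$ and $b\le1$. In the remaining case $\beta>2$, $\frac12<\alpha<1$ we have $-\log P(\pm Q_R\ge bR^\alpha)=O(R^{2\alpha-1})$.
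\end{theorem}

The regimes have simple interpretations. For $\alpha<1$ the deviation is produced by many small displacements across the circle, and it has a Gaussian cost. For $1<\alpha<2$ an annulus of width of order $R^{\alpha-1}$ is emptied, and its points are packed on the other side of the circle. For $\alpha\ge2$ the empty region is at least comparable to the disc. The line $\alpha=2$ is the analogue of the theorem of \cite{HV}. Since $I(0)=\frac18$, it contains the hole probability
\[
P\big(\cX(D(0,R))=0\big)=e^{-\frac\beta8R^4(1+o(1))}.
\]
Two things are left open. We do not identify the constants for $\alpha\le1$, and we do not prove the predicted upper bound on the probability when $\beta>2$ and $\alpha<1$.

Let us recall the earlier work. For $\beta=2$ the number of points in a disc is a sum of independent Bernoulli variables, and very precise results are available \cite{JLM,Shirai,FL}. The same exponents were established for the zeros of the Gaussian entire function by Nazarov, Sodin and Volberg \cite{NSV}, and for the hierarchical Coulomb gas by Nishry and Yakir \cite{NY}. The perimeter law for the variance was derived by Martin and Yalcin \cite{MY} under clustering assumptions.

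For general $\beta$, local laws down to the microscopic scale are due to Armstrong and Serfaty \cite{AS}, and smooth linear statistics are treated in \cite{LS,BBNY,Serfaty}. Thoma \cite{Thoma} proved overcrowding bounds of the predicted order in the regime $\alpha>2$, together with bounds on smaller excesses. Lebl\'e \cite{Leble1} proved that the variance of the number of points is $o(R^2)$. His tail bound at the scale $\alpha=1$ has the form $\exp(-(\log R)^c)$. He also showed that infinite plasmas are translation invariant \cite{Leble2}, and the upper bound on the variance in Theorem \ref{thm:main} can be deduced from that result and \cite{Serfaty} as well. To our knowledge, the law was not known for any $\beta\ne2$ in either of the regimes $\frac12<\alpha\le1$ and $1<\alpha<2$.
\medskip

Theorem \ref{thm:main} follows from three results on the finite system. Fix $\kappa\in(0,1)$ and call $\cB=D(0,\kappa\sqrt N)$ the bulk. Unless we say otherwise, constants depend only on $\beta$ and $\kappa$. They never depend on $N$.

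\begin{theorem}\label{thm:electro}
Fix $\beta>0$. There is a constant $\lambda_0$ with the following property. Let $R\ge1$ and $k\ge0$ be real numbers with $\lambda=|k-R^2|/R\ge\lambda_0$, and suppose that $D(x,2\max(R,\sqrt k))\subset\cB$. Let $A$ be the event $\{X(D(x,R))\ge k\}$ if $k>R^2$, and the event $\{X(D(x,R))\le k\}$ if $k<R^2$. Then
\[
-\log P(A)=\beta R^4I(k/R^2)\big(1+O(\lambda^{-1/3})\big).
\]
\end{theorem}

\begin{theorem}\label{thm:perim}
Fix $\beta>0$, and let $D=D(x,R)$ with $D(x,2R)\subset\cB$.
\begin{enumerate}
\item[(i)] For every $b>0$ there are $c_b,R_b>0$ such that for $R\ge R_b$
\[
P(|X(D)-R^2|\ge bR)\le e^{-c_bR}.
\]
\item[(ii)] There are $c,C>0$ such that for all real $m$ and $\sqrt R\le Q\le cR$
\[
P(|X(D)-m|\ge Q)\ge e^{-CQ^2/R}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:gauss}
Fix $0<\beta\le2$. Let $\Omega$ be a nonempty Borel set whose $1$-neighborhood lies in $\cD$, and let $L$ be the area of the $1$-neighborhood of $\partial\Omega$. Then for all $Q>0$
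\[
P(|X(\Omega)-EX(\Omega)|\ge Q)\le2\exp\big(-c\min(Q^2/L,\,Q)\big).
\]
\end{theorem}

Theorem \ref{thm:gauss} applies to sets of any shape. In this generality it is not expected to hold at very low temperature, where the plasma is believed to form a solid whose rows can line up with a straight boundary.

The proofs proceed by tilting the external field. In Section \ref{s:prop} we collect the properties of the tilted gases and state an estimate on their electric potential, which is proved in Section \ref{s:pot}. Theorems \ref{thm:electro}, \ref{thm:perim} and \ref{thm:gauss} are proved in Sections \ref{s:electro}, \ref{s:move} and \ref{s:gauss}. In Section \ref{s:limit} we pass to the limit and obtain Theorem \ref{thm:main}. The Appendix contains the facts that we need about $I$. Apart from textbook material, the only external input is H\"ormander's estimate in one complex variable.

\section{Properties of the tilted gases}\label{s:prop}

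Consider the density (\ref{gas}) with a general $V$ for which it can be normalized, and let $\rho_n$ be its $n$-point correlation function. Set
\[
U_j(z)=\sum_{i\ne j}\log|z-z_i|-V(z).
\]
Given the other points, $z_j$ has density proportional to $e^{\beta U_j}$. Integrating out $z_j$ we get, for every function $\omega\ge0$ and finite $V$,
\begin{equation}\label{swap}
E\sum_j\omega(z_j)\,e^{\beta(U_j(x)-U_j(z_j))}=\rho_1(x)\int\omega .
\end{equation}
Identities of this type were used by Ameur \cite{Ameur}. The next lemma is essentially due to Thoma \cite{Thoma}. We include a short proof of the version that we need.

\begin{lemma}\label{lem:corr}
Suppose that $V=V_1+V_2$, where $|z|^2-V_1$ is subharmonic and $\beta|V_2|\le1$. Then $\rho_n\le C^n$ for all $n$, where $C$ depends only on $\beta$.
\end{lemma}

\begin{proof}
Let $p$ be the conditional density of $z_1$. The mean of $U_1+V_2$ over the circle with center $z$ and radius $r$ exceeds its value at $z$ by at least $-r^2+\sum_{i\ge2}\log^+(r/|z-z_i|)$. By Jensen's inequality,
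\begin{equation}\label{submean}
p(z)\le e^{2+\beta r^2}\prod_{i\ge2}\min\Big(1,\frac{|z-z_i|}r\Big)^\beta\cdot\frac1{2\pi}\int_0^{2\pi}p(z+re^{it})\,dt .
\end{equation}
Let $S=\sup_xEX(D(x,1))\le N$. Averaging (\ref{submean}) over $r<1$ gives $\rho_1\le CS$. If $z$ and at least $m$ of the points $z_2,\dots,z_N$ lie in $D(x,1)$, then averaging over $4<r<5$ gives $p(z)\le C2^{-\beta m}\int_{D(x,6)}p$. Hence
\[
E\big[X(D(x,1))\,\ind(X(D(x,1))>m)\big]\le C2^{-\beta m}EX(D(x,6))\le C'2^{-\beta m}S.
\]
For a large constant $m$ this gives $S\le m+S/2$, so $\rho_1\le C$. Conditioning on points $y_1,\dots,y_{n-1}$ replaces $V_1$ by $V_1-\sum_l\log|\cdot-y_l|$, which preserves the hypothesis. Thus $\rho_n\le C\rho_{n-1}$.
\end{proof}

In particular, the number of points in a disc of fixed radius has uniformly bounded exponential moments.

Let $M\ge4$. We call a real function $h$ \emph{$M$-admissible} if it has a Lipschitz gradient, is supported in $\cB$, and $V=V_0+h$ satisfies
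\[
M^{-1}\le\Delta V\le M\qquad\text{a.e.}
\]
Then $th$ is also $M$-admissible for $0\le t\le1$. We write $P_h$ and $E_h$ for the gas with this $V$, so that $P=P_0$. Its equilibrium measure is $\mu_h=\frac1{2\pi}\Delta V\,\ind_{\cD}\,dz$, which has mass $N$. Define
\[
\wh V=V\ \text{ in }\cD,\qquad \wh V(z)=\tfrac N2+N\log\big(|z|/\sqrt N\big)\ \text{ outside }\cD.
\]
Then
\begin{equation}\label{conf}
\Delta\wh V=2\pi\mu_h,\qquad V(z)-\wh V(z)\ge\tfrac12(|z|-\sqrt N)_+^2 .
\end{equation}
Our main object is the random potential
\[
W(z)=\sum_j\log|z-z_j|-\wh V(z).
\]
Up to a constant it is the convolution of $\log|\cdot|$ with $X-\mu_h$. Suppose that $f$ has a Lipschitz gradient, $f\to0$ at infinity, and $\Delta f$ has compact support. Then $\int\Delta f=0$ and $f=\frac1{2\pi}\log|\cdot|*\Delta f$, so
\begin{equation}\label{green}
X(f)-\mu_h(f)=\frac1{2\pi}\int\Delta f\cdot W .
\end{equation}

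The following estimate is proved in the next section. It is important that it holds for all admissible tilts, with only a logarithmic dependence on $M$.

\begin{theorem}\label{thm:pot}
If $h$ is $M$-admissible, then for all $x,y\in\cB$
\[
\|W(x)-W(y)\|_{L^2(P_h)}\le C\log\big(M(2+|x-y|)\big).
\]
\end{theorem}

\begin{corollary}\label{cor:fluct}
Let $h$ be $M$-admissible. Let $f$ have a Lipschitz gradient and be supported in a disc contained in $\cB$. Suppose that this disc has radius at most $r$, or else that $f$ is radial about its center and $\Delta f$ is supported in a concentric annulus of width at most $r$. Then
\[
\|X(f)-\mu_h(f)\|_{L^2(P_h)}\le C\|\Delta f\|_1\log\big(M(2+r)\big).
\]
\end{corollary}

\begin{proof}
In the first case we subtract from $W$ in (\ref{green}) its value at the center. In the second case $\Delta f$ has integral zero over every angular sector. We may therefore subtract from $W(z)$ the value of $W$ at the point where the ray through $z$ meets a fixed circle of the annulus. In both cases Minkowski's inequality and Theorem \ref{thm:pot} give the claim.
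\end{proof}

Since $\kappa$ is arbitrary, for large $N$ these statements also apply within any fixed distance of $\cB$. We will use this without further comment.

\section{Analysis of the potential $W$}\label{s:pot}

The identity (\ref{swap}) shows that the potential at a particle cannot be much lower than $W(x)$. Away from the particles $W$ is superharmonic, so this lower bound extends to the whole plane. Maximum principles have been applied to Coulomb gases in related ways in \cite{LRY,Thoma2}.

\begin{proof}[Proof of Theorem \ref{thm:pot}]
We dilate the plane by the factor $\sqrt M/2$ and keep the same notation. This changes $W$ by a constant and the right side of the claim by a bounded factor. Now $4M^{-2}\le\Delta V\le4$, so Lemma \ref{lem:corr} applies. With $\ell=(1-\kappa)\sqrt{MN}/2$ the disc $D(x,\ell)$ lies in the droplet. Define
\[
\br z=1+\min(|z-x|,\ell),\qquad \wt W(z)=\sum_j\log\max(|z-z_j|,1)-\wh V(z).
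\]

We first bound $\wt W$ from below at the particles. Apply (\ref{swap}) with
\[
\omega(z)=|z-x|^\beta\br z^{-\beta-3}e^{-\beta(V-\wh V)(z)} .
\]
By (\ref{conf}) we have $\int|z-x|^\beta e^{-\beta(V-\wh V)}\le C\ell^{\beta+2}$, and hence $\int\omega\le C$. Moreover $U_j(x)=W(x)-\log|x-z_j|$ and $U_j(z_j)\le\wt W(z_j)-(V-\wh V)(z_j)$. Thus the random variable $A_1\ge0$ defined by
\[
e^{\beta A_1}=1+\sum_j\br{z_j}^{-\beta-3}e^{\beta(W(x)-\wt W(z_j))}
\]
satisfies $E_he^{\beta A_1}\le C$. Next let $n_j=X(D(z_j,4))$ and $e^{A_2}=1+\sum_j\br{z_j}^{-3}e^{n_j}$. Lemma \ref{lem:corr}, applied conditionally on $z_j$, gives
\[
E_he^{A_2}\le 1+CE_h\sum_j\br{z_j}^{-3}\le C+CN(1+\ell)^{-3}\le C'.
\]
By the definitions, for every $j$ we have
\begin{equation}\label{atpart}
\wt W(z_j)\ge W(x)-A_1-(1+3/\beta)\log\br{z_j},\qquad n_j\le A_2+3\log\br{z_j}.
\end{equation}

To absorb the logarithms we introduce the barrier
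\[
g(z)=\frac\gamma2\log\big(\gamma^2M^2+\min(|z-x|,\ell)^2\big),\qquad\gamma=25+3/\beta .
\]
It is $1$-Lipschitz, it satisfies $g(z)\ge\gamma\log\br z-\gamma$, and in the sense of distributions
\[
\Delta g\le\frac2{\gamma M^2}\ind_{D(x,\ell)}\le\Delta\wh V.
\]
So $g-\wh V$ is superharmonic on $\CC$. The function $\wt W+g$ is continuous on the Riemann sphere and harmonic near infinity. It is superharmonic outside the closed unit discs around the particles. It therefore attains its minimum $m_*$ at a point $z_*$ with $|z_*-z_j|\le1$ for some $j$.

Let $u=\wt W+g-m_*$, so that $u\ge0$ and $u(z_*)=0$. Each function $\log\max(|\cdot-z_i|,1)$ is $1$-Lipschitz, and it is harmonic in $D(z_*,2)$ unless $z_i\in D(z_j,4)$. Hence the mean of $u$ over $D(z_*,2)$ is at most $2n_j$. Since $u\ge0$, its mean over $D(z_j,1)$ is at most $8n_j$. As $\Delta\wt W\ge-4$ and $g$ is $1$-Lipschitz, it follows that $u(z_j)\le8n_j+2$. Together with (\ref{atpart}) and the choice of $\gamma$ this gives
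\[
\wt W(y)+g(y)\ge m_*\ge\wt W(z_j)+g(z_j)-8n_j-2\ge W(x)-A_1-8A_2-\gamma-2 .
\]
By Lemma \ref{lem:corr}, the difference $\wt W(y)-W(y)=\sum_i\log^+(1/|y-z_i|)$ is bounded in $L^2$. Also $g(y)\le C\log(M(2+|x-y|))$. This proves the required bound for $(W(x)-W(y))_+$. Exchanging $x$ and $y$ completes the proof.
\end{proof}

We record one consequence for later use.

\begin{lemma}\label{lem:lower}
For $h=0$ and large $N$ we have $\rho_1\ge c>0$ on $\cB$.
\end{lemma}

\begin{proof}
Let $x\in\cB$. Corollary \ref{cor:fluct}, applied to a bump function, gives a constant $r$ such that $D(x,r)$ contains a particle with probability at least $3/4$. For such a particle $U_j(x)\ge W(x)-\log r$. Since $\Delta U_j\ge-2$, the value $U_j(z_j)$ is at most $1$ plus the mean of $W$ over $D(z_j,1)$. Hence
\[
U_j(z_j)-U_j(x)\le1+\log r+\int_{D(x,r+1)}|W-W(x)| .
\]
By Theorem \ref{thm:pot}, the right side is at most a constant with probability at least $3/4$. Now use (\ref{swap}) with $\omega=\ind_{D(x,r)}$.
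\end{proof}

\section{The deviations larger than the perimeter}\label{s:electro}

In this section we prove Theorem \ref{thm:electro}. Put
\[
D=D(x,R),\quad a=R^2,\quad Q=|k-a|=\lambda R,\quad\theta=\lambda^{-2},\quad\eps=\lambda^{-1/3},
\]
and let $\cE(a,k)=a^2I(k/a)=\big|\int_a^k\frac{(k-s)^2}{4s}ds\big|$. By Lemma \ref{lem:energy} in the Appendix,
\[
\cE(a,k)\ge cQ\min(\lambda^2,Q)\ge cQ\lambda .
\]
Thus errors of size $O(Q\log\lambda)$ in $\log P(A)$ are allowed.

We use the radial variable $s=|z-x|^2$, in which $\mu_0$ becomes Lebesgue measure. Consider a pair $a',k'\ge0$ with
\[
a/2\le a'\le2a,\qquad 0<Q':=|k'-a'|\le2Q,\qquad k'\le2\max(a,k).
\]
For $s$ between $a'$ and $k'$ let
\[
q(s)=(1-\theta)(k'-s)\min\Big(1,\frac{|s-a'|}{\theta Q'}\Big),
\]
and let $q=0$ elsewhere. Define
\[
h(z)=-\int_{|z-x|^2}^\infty\frac{q(s)}{2s}\,ds,\qquad\Phi=\mu_0(h)-X(h).
\]
Then $dP_h/dP=e^{\beta\Phi}/Ee^{\beta\Phi}$, and direct computation gives
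\begin{equation}\label{radial}
\Delta h=2q'(s),\qquad\mu_h(D(x,\sqrt s))=s+q(s),\qquad\mu_0(h)=-\tfrac12\int q .
\end{equation}
So $\mu_h$ is obtained from $\mu_0$ by moving almost all the mass between $a'$ and $k'$ to a thin layer next to $s=a'$. Comparing $q$ with $k'-s$ we also get
\begin{equation}\label{Eq}
\int\frac{q^2}{4s}\,ds=\cE(a',k')+O(\theta Q^3/a)=\cE(a',k')+O(Q).
\end{equation}

\begin{lemma}\label{lem:tilt}
With the notation above,
\[
\|\Phi-2\cE(a',k')\|_{L^2(P_h)}\le CQ\log\lambda,\qquad\big|\log Ee^{\beta\Phi}-\beta\cE(a',k')\big|\le CQ\log\lambda .
\]
\end{lemma}

\begin{proof}
We have $\theta-1\le q'\le1/\theta$, so $h$ is $3\lambda^2$-admissible. Moreover $\|\Delta h\|_1\le CQ$, and $\Delta h$ is supported in an annulus of width $|\sqrt{k'}-\sqrt{a'}|\le C\lambda$. An integration by parts gives $\mu_0(h)-\mu_{th}(h)=t\int q^2/(2s)\,ds$. Corollary \ref{cor:fluct} and (\ref{Eq}) now show that
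\[
\|\Phi-2t\cE(a',k')\|_{L^2(P_{th})}\le CQ\log\lambda,\qquad0\le t\le1.
\]
The first claim is the case $t=1$. The second follows from $\log Ee^{\beta\Phi}=\beta\int_0^1E_{th}\Phi\,dt$.
\end{proof}

\begin{proof}[Proof of the upper bound on $P(A)$ in Theorem \ref{thm:electro}]
Take $(a',k')=(a,k)$. If $k>a$, then $h\le0$ everywhere and $h=h(x)$ on $D$. If $k<a$, then $0\le h\le h(x)\ind_D$. In both cases $X(h)\le kh(x)$ on the event $A$. By (\ref{radial}) and (\ref{Eq}), on this event
\[
\Phi\ge\int\frac{q(s)(k-s)}{2s}\,ds\ge\int\frac{q^2}{2s}\,ds\ge2\cE(a,k)-CQ.
\]
Markov's inequality and Lemma \ref{lem:tilt} give $\log P(A)\le-\beta\cE(a,k)+CQ\log\lambda$.
\end{proof}

\begin{proof}[Proof of the lower bound on $P(A)$ in Theorem \ref{thm:electro}]
Let $d=\eps\min(Q,a)$ and choose
\[
(a',k')=\begin{cases}(a-2d,\ k+\eps Q)&\text{if }k>a,\\ (a+2d,\ (k-\eps Q)_+)&\text{if }k<a.\end{cases}
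\]
By Lemma \ref{lem:energy} we have $\cE(a',k')\le(1+C\eps)\cE(a,k)$. It is therefore enough to prove that
\begin{equation}\label{goal}
P(A)=Ee^{\beta\Phi}\cdot E_h\big[\ind_Ae^{-\beta\Phi}\big]\ge e^{-\beta\cE(a',k')-CQ\log\lambda}.
\end{equation}
By Lemma \ref{lem:tilt} and Chebyshev's inequality, this holds whenever $P_h(A)\ge\frac12$. Note that $\theta Q'\le2R/\lambda\le d/2$ if $\lambda_0$ is large.

If $k>a$, let $f$ be a smooth radial cutoff which equals $1$ for $s\le a-d$ and $0$ for $s\ge a$. Then $X(D)\ge X(f)$, and (\ref{radial}) gives $\mu_h(f)\ge k'-\theta Q'\ge k+\eps Q/2$. If $\eps Q\le k<a$, let $f$ equal $1$ for $s\le a$ and $0$ for $s\ge a+d$. Then $X(D)\le X(f)$ and $\mu_h(f)\le k'+\theta Q'\le k-\eps Q/2$. In both cases we can take $\|\Delta f\|_1\le Ca/d$, and Corollary \ref{cor:fluct} gives
\[
\frac{\|X(f)-\mu_h(f)\|_{L^2(P_h)}}{\eps Q}\le\frac{Ca\log\lambda}{\eps^2Q\min(Q,a)}\le\frac{C\log\lambda}{\lambda^{1/3}} .
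\]
So $P_h(A)\ge\frac12$ if $\lambda_0$ is large.

It remains to treat the case $k<a$, $k<\eps Q$. Here $k'=0$ and $a/2\le Q\le a$, and we empty $D$ completely. Since $h\ge0$, we always have $\Phi\le\mu_0(h)\le(a')^2/4=2\cE(a',0)$. Thus (\ref{goal}) will follow from
\begin{equation}\label{empty}
P_h(X(D)=0)\ge e^{-CQ\log\lambda}.
\end{equation}
On $D'=D(x,\sqrt{a+d})$ we have $\Delta V=2\theta$ and $\theta|z-x|^2\le8$. If $p$ is the conditional density of one point given the others, then $p(z)e^{\beta\theta|z-x|^2/2}$ is subharmonic in $D'$. Its circular means increase with the radius, so
\[
\int_{D'}p\le\frac C\eps\int_{D'\setminus D}p .
\]
Fix the set of indices of the points that lie in $D'$, and apply this inequality to each of these points in turn. Summing over the index sets of size at most $5a$ gives
\[
P_h(X(D')\le5a)\le(C/\eps)^{5a}\,P_h(X(D)=0).
\]
Finally, apply Corollary \ref{cor:fluct} to a cutoff which equals $1$ on $D(x,3R/2)$ and is supported in $D(x,2R)$. Since $\mu_h(D(x,2R))=4a$ and $R\ge\lambda\ge\lambda_0$, the left side is at least $\frac12$. This proves (\ref{empty}).
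\end{proof}

\section{The cost of moving the points}\label{s:move}

This section is devoted to Theorem \ref{thm:perim}. Both parts follow from a bound on the entropy cost of displacing the points by a smooth vector field. The device of adding the costs of two opposite displacements goes back to Fr\"ohlich and Pfister \cite{FP}. Area-preserving local translations of the plasma were used by Lebl\'e \cite{Leble1,Leble2}.

Throughout the section $h$ is smooth and supported in $\cB$, and
\[
\tau=\sup_z\max\big(|h(z)|,\|\nabla^2h(z)\|\big)\le\tfrac14.
\]
Such an $h$ is $4$-admissible. Put $\nu=X-\mu_0$ and $W_0=W+h$. Since $h$ is bounded, formula (\ref{green}), Theorem \ref{thm:pot} and Corollary \ref{cor:fluct} remain true under $P_h$ with $\mu_0,W_0$ in place of $\mu_h,W$. We fix a smooth radial cutoff $\chi$ which equals $1$ on $D(0,1)$ and is supported in $D(0,2)$, and we set $\Gamma(z)=(1-\chi(z))/z^2$.

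Let $v:\CC\to\CC$ be smooth and compactly supported, with $\|\nabla v\|\le\frac12$. Let $P_h^v$ be the law of $(z_j+v(z_j))_{j\le N}$ under $P_h$, and define
\[
K(z,y)=\Big(\frac{v(z)-v(y)}{z-y}\Big)^2,\qquad B(v)=E_h\Big[\sum_{i<j}\re K(z_i,z_j)+\sum_j|v(z_j)|^2\Big].
\]

\begin{lemma}\label{lem:entropy}
The relative entropy satisfies
\[
H(P_h^v\,|\,P_h)\le\beta B(v)+C\iint|K|^2+C\int\|\nabla v\|^2+C\tau\int|v|^2 .
\]
\end{lemma}

\begin{proof}
By a change of variables, $H(P_h^v|P_h)+H(P_h^{-v}|P_h)$ is the $P_h$-expectation of
\begin{multline*}
-\beta\sum_{i<j}\log|1-K(z_i,z_j)|-\sum_j\log\det\big(1-(\nabla v(z_j))^2\big)\\
+\beta\sum_j\big[V(z_j+v(z_j))+V(z_j-v(z_j))-2V(z_j)\big].
\end{multline*}
Both entropies are nonnegative. We have $-\log|1-K|\le\re K+C|K|^2$, the logarithm of the determinant is $O(\|\nabla v\|^2)$, and the bracket is at most $(1+\tau)|v(z_j)|^2$. Lemma \ref{lem:corr} completes the proof.
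\end{proof}

\begin{proposition}\label{prop:transl}
For every $r\ge1$ and $\eps>0$ there are $\tau_0,N_0>0$ such that the following holds for $\tau\le\tau_0$, $N\ge N_0$ and $x\in\cB$.
\begin{enumerate}
\item[(i)] If $|e|\le r$, then the $P_h$-laws of the restrictions of $\sum_j\delta_{z_j}$ and $\sum_j\delta_{z_j+e}$ to $D(x,r)$ are within $\eps$ in total variation.
\item[(ii)] If $|f|\le\ind_{D(x,r)}$, then $|E_h\nu(f)|\le\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof constants may depend on $r$. We use coordinates centered at $x$ and write $\br z=2+|z|$. Choose a smooth real function $\phi$ supported in $D(0,4r)$ such that the divergence-free field $v_0=i\db\phi$ equals $e$ on $D(0,3r)$. Let
\[
v(z)=\delta\sum_{j=1}^n\frac1j\,v_0(2^{-j}z),\qquad\delta^{-1}=\sum_{j=1}^n\frac1j,
\]
where $n$ is large and $N$ is large in terms of $n$. Then $v=e$ on $D(0,3r)$, $v$ is supported in $D(0,2^{n+2}r)$, and
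\begin{equation}\label{vbound}
\|\nabla^pv(z)\|\le\frac{C\delta}{\br z^p\log\br z}\quad(p=1,2),\qquad\int\|\nabla v\|^2\log\br z\,dz\le C\delta .
\end{equation}

Split $K=K_0+K_1$ with $K_1(z,y)=(v(z)-v(y))^2\Gamma(z-y)$, and suppose that $|z|\le|y|$. If $|z-y|\le\br y/2$, then (\ref{vbound}) gives
\[
|K|\le\frac{C\delta^2}{\br y^2\log^2\br y},\qquad|\Delta_z\Delta_yK_1|\le\frac{C\delta^2}{\br y^2\log^2\br y}\,\br{z-y}^{-4}.
\]
Otherwise it gives
\[
|K|\le\frac{C\delta^2\log^2(2\br y/\br z)}{\br y^2\log^2\br z},\qquad|\Delta_z\Delta_yK_1|\le\frac{C\delta^2\log^2\br y}{\br z^2\br y^4}.
\]
Since $K_0$ vanishes for $|z-y|\ge2$, integration yields
\begin{equation}\label{Kbound}
\iint|K|^2+\iint|K_0|+\iint|\Delta_z\Delta_yK_1|\log^2\br{z-y}\le C\delta^2 .
\end{equation}

Next we compute $B(v)$. Let $Sf(z)=-\frac1\pi\,\mathrm{p.v.}\!\int f(y)(z-y)^{-2}dy$ be the Beurling transform. It satisfies $S\db=\db S=\partial$ on test functions, and $S\ind_{\cD}=0$ in $\cD$. Since $v$ is $i\db$ of a real test function, we have $Sv=-\bar v$. Therefore
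\[
\int K(z,y)\,\mu_0(dy)=2vSv-S(v^2)=-2|v|^2-S(v^2),
\]
and $\mu_0(S(v^2))=\frac1\pi\int v^2\,S\ind_{\cD}=0$. When we substitute $X=\mu_0+\nu$ in $B(v)$, the deterministic terms cancel and we are left with
\[
B(v)=\tfrac12\re E_h\iint_{z\ne y}K\,d\nu\,d\nu-E_h\nu(G),\qquad G=|v|^2+\re S(v^2).
\]
The function $G$ tends to $0$ at infinity. In real components, using $\operatorname{div}v=0$,
\[
\Delta G=\Delta|v|^2+4\re\partial^2(v^2)=2\sum_{i,j}\partial_i\partial_j(v_iv_j)=2\tr\big((\nabla v)^2\big).
\]
So (\ref{green}), Theorem \ref{thm:pot} and (\ref{vbound}) give $|E_h\nu(G)|\le C\delta$. The contribution of $K_0$ is $O(\delta^2)$ by Lemma \ref{lem:corr} and (\ref{Kbound}). To $K_1$ we apply (\ref{green}) in each variable. The kernel $\Delta_z\Delta_yK_1$ has integral zero in each variable, and it vanishes unless both $z$ and $y$ are within distance $2$ of the support of $v$. Thus
\[
\iint K_1\,d\nu\,d\nu=-\frac1{8\pi^2}\iint\Delta_z\Delta_yK_1\cdot\big(W_0(z)-W_0(y)\big)^2\,dz\,dy .
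\]
By Theorem \ref{thm:pot} and (\ref{Kbound}), the expectation of this is $O(\delta^2)$.

Lemma \ref{lem:entropy} now gives $H(P_h^v|P_h)\le C\delta+C4^n\tau$. Since $\delta\to0$ as $n\to\infty$, we can make this as small as we like by choosing first $n$ and then $\tau_0$. Part (i) follows from Pinsker's inequality.

For (ii) let $f_\ell$ be the convolution of $f$ with a smooth probability density scaled to $D(0,\ell)$, $\ell\ge2$. Then $\mu_0(f_\ell)=\mu_0(f)$ and $\|\Delta f_\ell\|_1\le C\ell^{-2}$. By Corollary \ref{cor:fluct} we can fix $\ell$ so that $|E_h\nu(f_\ell)|\le\eps/2$. The function $f_\ell$ is an average of translates of $f$, whose linear statistics are bounded in $L^2$ by Lemma \ref{lem:corr}. Part (i), with radius $r+\ell$ and a sufficiently small error, gives $|E_hX(f_\ell)-E_hX(f)|\le\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perim} (i)]
Fix $\eps\in(0,1)$ and then $r\ge2$ with $r^{-1}\log r\le\eps$. For $R\ge2r$ choose smooth radial functions $f,f_1$ with
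\begin{align*}
&\ind_D\le f\le\ind_{D(x,R+\eps)},&&\|\nabla^2f\|\le C\eps^{-2},\\
&\ind_D\le f_1\le\ind_{D(x,R+r)},&&\|\Delta f_1\|_1\le CR/r .
\end{align*}
Let $h=-tf/\beta$ with $0\le t\le t_0$, where $t_0=t_0(\eps)$ is small. Corollary \ref{cor:fluct} gives $|E_h\nu(f_1)|\le C\eps R$. The difference $f-f_1$ is a sum of at most $CR$ functions bounded by $1$, each supported in a disc of radius $2r$. If $t_0$ is small enough and $R$ (hence $N$) is large enough, then Proposition \ref{prop:transl} (ii) applies to each of them. So $|E_h\nu(f)|\le C_1\eps R$, with $C_1$ independent of $\eps$. Integrating in $t$ we obtain
\[
\log Ee^{t_0\nu(f)}\le C_1t_0\eps R .
\]
Since $X(D)\le X(f)$ and $\mu_0(f)\le R^2+3\eps R$, Markov's inequality gives
\[
P\big(X(D)\ge R^2+(C_1+4)\eps R\big)\le e^{-t_0\eps R}.
\]
The lower tail is treated in the same way, with $\ind_{D(x,R-\eps)}\le f\le\ind_D$ and negative $t$. As $\eps$ is arbitrary, the claim follows.
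\end{proof}

For the lower bound we push the points across the circle.

\begin{proposition}\label{prop:push}
There are $c_0,c,C>0$ with the following property. Let $D$ be as in Theorem \ref{thm:perim}, let $\sqrt R\le Q\le cR$, and fix a sign. If $P(\pm(X(D)-m)\ge0)\ge1-c_0$, then
\[
P\big(\pm(X(D)-m)\ge Q\big)\ge e^{-CQ^2/R}.
\]
\end{proposition}

\begin{proof}
By taking $c$ small we may assume that $R$ is large. Let $v_0$ be a smooth radial field with bounded derivatives, supported in the annulus $\mathcal A=\{||z-x|-R|\le1\}$, which equals the outward unit vector where $||z-x|-R|\le\frac12$. Take $h=0$ and $v=\mp tv_0$, where $t>0$ is at most a small constant. We claim that
\begin{equation}\label{pushcost}
H(P^v|P)\le Ct^2R .
\end{equation}
We have $|K(z,y)|\le Ct^2(1+|z-y|)^{-2}(\ind_{\mathcal A}(z)+\ind_{\mathcal A}(y))$, so the error terms in Lemma \ref{lem:entropy} are $O(t^2R)$. The same is true of $EX(|v|^2)$. Now write
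\[
K=\chi(z-y)K-2v(z)v(y)\Gamma(z-y)+\big(v(z)^2+v(y)^2\big)\Gamma(z-y).
\]
The first two terms have $L^1$ norm $O(t^2R)$, so by Lemma \ref{lem:corr} they contribute $O(t^2R)$ to $B(v)$. The third contributes $\re E\sum_iv(z_i)^2Y(z_i)$, where $Y=\Gamma*X$. Since $S\ind_{\cD}=0$ in $\cD$ and $\chi$ is radial, $\Gamma*\mu_0$ vanishes near $\mathcal A$. There (\ref{green}) gives $Y=\frac1{2\pi}\Delta\Gamma*W$, and $\Delta\Gamma$ is supported in $D(0,2)$ with integral zero. By Theorem \ref{thm:pot}, the supremum of $|Y|$ over a unit disc that meets $\mathcal A$ is bounded in $L^2$. Covering $\mathcal A$ by $CR$ unit discs and using the Cauchy--Schwarz inequality proves (\ref{pushcost}).

The displacement changes $X(D)$ by $\pm n_t$, where $n_t$ is the number of points between the circles of radii $R$ and $R\pm t$. If $tR\ge1$, then Lemmas \ref{lem:lower} and \ref{lem:corr} give $En_t\ge ctR$ and $En_t^2\le C(tR)^2$. By the Paley--Zygmund inequality, $P(n_t\ge c_1tR)\ge2c_0$ for some $c_0,c_1\in(0,1)$. Take $t=Q/(c_1R)$. Then the event $A=\{\pm(X(D)-m)\ge Q\}$ has $P^v(A)\ge c_0$. The entropy inequality
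\[
P^v(A)\log\frac1{P(A)}\le H(P^v|P)+\log2
\]
and (\ref{pushcost}) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perim} (ii)]
If $P(X(D)<m-Q)>c_0$, the claim holds because $Q^2/R\ge1$. Otherwise we apply Proposition \ref{prop:push} with the plus sign, and with $m-Q$ and $2Q$ in place of $m$ and $Q$.
\end{proof}

\section{The Gaussian bound for $\beta\le2$}\label{s:gauss}

Let $\cP$ be the space of complex polynomials in one variable of degree at most $N-1$. Theorem \ref{thm:gauss} will follow from the next inequality, which requires no smoothness or convexity of $V$.

\begin{theorem}\label{thm:var}
Let $0<\beta\le2$. Suppose that $V$ is measurable and locally bounded, and that $e^{-\beta V}$ decays faster than every power. Put $P_1(z)=\prod_{j\ge2}(z-z_j)$. Then, under (\ref{gas}), every bounded symmetric function $F$ satisfies
\[
\Var F\le N\,E\left[\min_{p\in\cP}E\left(\Big|F-\frac{p(z_1)}{P_1(z_1)}\Big|^2\ \bigg|\ z_2,\dots,z_N\right)\right].
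\]
\end{theorem}

If only constant multiples of $P_1$ are allowed for $p$, this becomes the spectral gap inequality for resampling one point. For discrete determinantal measures raised to a power in $[0,1]$, that inequality is due to Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}. It bounds the variance of $X(\Omega)$ by the area of $\Omega$. The freedom to choose any $p\in\cP$ is what lets us replace the area by the perimeter. The range $\beta\le2$ also appears in Berman's deviation inequalities for smooth statistics \cite{Berman}.

We use H\"ormander's estimate \cite{Hormander} in the following form. Let $\phi$ be subharmonic on $\CC$, and suppose that $\Delta\phi\ge4c>0$ in a neighborhood of the compact support of $\psi$. Then $\db u=\psi$ has a solution with
\begin{equation}\label{horm}
\int|u|^2e^{-\phi}\le c^{-1}\int|\psi|^2e^{-\phi},
\end{equation}
provided that the right side is finite. See \cite{Berndtsson} for smooth strictly subharmonic weights. The stated form follows by mollifying $\phi$, adding $\eps|z|^2$, and taking a weak limit as the weights decrease to $\phi$. The use of $\wh V$ as a weight, in order to obtain polynomial solutions, is as in \cite{AHM}.

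\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Let $\Lambda(t)=\log Ee^{tX(\Omega)}$ and $|t|\le1$. Then $\Lambda''(t)$ is the variance of $X(\Omega)$ in the gas with $V=V_0-\frac t\beta\ind_\Omega$. Let $\Sigma$ be the $1$-neighborhood of $\partial\Omega$. Mollifying $\ind_\Omega$ gives a smooth function $f$, compactly supported in $\cD$, with
\[
|\ind_\Omega-f|+|\db f|\le C\ind_\Sigma .
\]
Fix distinct $z_2,\dots,z_N$, and let $\wh V_0$ be the function $\wh V$ for $h=0$. The weight $\phi=(2-\beta)\log|P_1|+\beta\wh V_0$ is subharmonic, and $\Delta\phi\ge2\beta$ in $\cD$. Let $u$ be the solution of $\db u=P_1\db f$ given by (\ref{horm}). Then $p=fP_1-u$ is entire. Since $e^{-\phi}\asymp|z|^{-2(N-1)-\beta}$ at infinity and $\int|u|^2e^{-\phi}<\infty$, we have $p\in\cP$. Using $\wh V_0\le V_0$, with equality in $\cD$, we get
\[
\int\Big|f-\frac p{P_1}\Big|^2|P_1|^\beta e^{-\beta V_0}\le\int|u|^2e^{-\phi}\le\frac2\beta\int|\db f|^2|P_1|^\beta e^{-\beta V_0}.
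\]
Replacing $V_0$ by $V$ on both sides costs a factor at most $e^2$. The term $\sum_{j\ge2}\ind_\Omega(z_j)$ of $X(\Omega)$ is absorbed by adding a multiple of $P_1$ to $p$. So for $F=X(\Omega)$ the minimum in Theorem \ref{thm:var} is at most $C$ times the conditional probability that $z_1\in\Sigma$. By Lemma \ref{lem:corr}, which applies to this $V$,
\[
\Lambda''(t)\le C\int_\Sigma\rho_1\le C'L,\qquad|t|\le1 .
\]
Thus $\Lambda(t)-tEX(\Omega)\le C'Lt^2/2$ for $|t|\le1$, and Markov's inequality gives the theorem.
\end{proof}

We will deduce Theorem \ref{thm:var} from a statement about two points. Let $V$ be as in that theorem, fix distinct $z_3,\dots,z_N$, and put $w(z)=e^{-\beta V(z)}\prod_{j\ge3}|z-z_j|^{\beta-2}$. Consider the Hilbert space
\[
\mathcal H_2=L^2\big(\CC^2,\ |z-y|^{\beta-2}w(z)w(y)\,dz\,dy\big).
\]
Let $\Pi_1$ and $\Pi_2$ be the orthogonal projections onto the functions that belong to $\cP$ in the first and in the second variable, respectively. Write $\Pi_i^\perp=1-\Pi_i$.

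\begin{lemma}\label{lem:two}
If $0<\beta\le2$ and $u\in\mathcal H_2$ is antisymmetric, then $\re\br{\Pi_1^\perp u,\Pi_2^\perp u}\ge0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:var}]
We use the squaring argument familiar from quantum spin systems \cite{Knabe}. Let $\cV=\prod_{i<j}(z_i-z_j)$, and consider the $L^2$ space on $\CC^N$ with weight $Z^{-1}|\cV|^{\beta-2}\prod_je^{-\beta V(z_j)}$. In this space $\|F\cV\|^2=E|F|^2$. Let $\Pi_i$ project onto the functions that belong to $\cP$ in the variable $z_i$. It acts separately for each value of the other variables.

The operator $\cL=\sum_i\Pi_i^\perp$ is nonnegative and preserves antisymmetry. For antisymmetric $u$, Lemma \ref{lem:two} applied to each pair of variables gives
\[
\|\cL u\|^2\ge\sum_i\|\Pi_i^\perp u\|^2=\br{u,\cL u}.
\]
So on antisymmetric functions the spectrum of $\cL$ lies in $\{0\}\cup[1,\infty)$. The kernel consists of the antisymmetric polynomials of degree at most $N-1$ in each variable, that is, of the multiples of $\cV$. For $u=F\cV$ we obtain
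\[
\Var F=\min_{c\in\CC}\|u-c\cV\|^2\le\br{u,\cL u}=N\|\Pi_1^\perp u\|^2,
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two}]
For $\beta=2$ the two projections commute and the claim is clear. Assume that $\beta<2$, and let $d=N-1$. Define the unitary involution $(\sigma A)(z,y)=-A(y,z)$. Let $\cK$ be the range of $\Pi_2$, and let $\cK_0\subset\cK$ be the space of antisymmetric polynomials of degree at most $d$ in each variable. Its dimension is $n_0=d(d+1)/2$. We will show that
\begin{equation}\label{neg}
\br{A,\sigma A}\le0\qquad\text{for all }A\in\cK\text{ with }A\perp\cK_0 .
\end{equation}

Let us first see why this suffices. If $u=\sigma u$ is orthogonal to $\cK_0$, then so is $A=\Pi_2u$, and (\ref{neg}) gives
\[
\|A\|^2=\br{u,\tfrac12(A+\sigma A)}\le\|u\|\,\|A\|/\sqrt2 .
\]
Hence $\|\Pi_2u\|^2\le\frac12\|u\|^2$, and by symmetry the same holds for $\Pi_1$. So on antisymmetric functions the operator $T=\Pi_1^\perp+\Pi_2^\perp$ vanishes on $\cK_0$ and is at least $1$ on its orthogonal complement. Thus $T^2\ge T$ there, which is the statement of the lemma.

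Call $A\in\cK$ \emph{regular} if $A(z,y)=\sum_{k=0}^dA_k(z)(y-z)^k$, where the functions $\phi_k=A_kw$ are smooth and compactly supported in $\CC\setminus\{z_3,\dots,z_N\}$. Regular elements are dense in $\cK$. Indeed, we may first restrict $z$ to a compact subset of this set, and there the norm of $A$ is equivalent to the sum of the unweighted $L^2$ norms of the $\phi_k$.

Suppose that (\ref{neg}) fails for some $A$. Then the bounded form $\br{\cdot,\sigma\cdot}$ is positive definite on $\cK_0\oplus\CC A$. By density it is also positive definite on some $(n_0+1)$-dimensional space of regular elements. To get a contradiction, we show that it is nonpositive on the regular elements that satisfy $n_0$ linear conditions.

For regular $A$ we have
\[
-\br{A,\sigma A}=\sum_{k,l=0}^d\iint\phi_k(z)\overline{\phi_l(y)}\,(y-z)^k(\bar z-\bar y)^l\,|z-y|^{\beta-2}\,dz\,dy .
\]
Let $\wh\phi(\xi)=\int\phi(z)e^{-i(\xi z+\bar\xi\bar z)}dz$. For $0<\beta<2$ the Fourier transform of $|z|^{\beta-2}$ is a positive multiple of $|\xi|^{-\beta}$. So with some $c_\beta>0$,
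\begin{equation}\label{fourier}
-\br{A,\sigma A}=c_\beta\int|\xi|^{-\beta}\sum_{k,l}(-i\partial)^k(i\db)^l\Big[\wh\phi_k\overline{\wh\phi_l}\Big](\xi)\,d\xi .
\end{equation}
The key point is that the derivatives of $|\xi|^{-\beta}$ factorize. For $\xi\ne0$,
\[
(i\partial)^k(-i\db)^l|\xi|^{-\beta}=b_k(\xi)\overline{b_l(\xi)}\,|\xi|^{-\beta},\qquad b_k(\xi)=(i\xi)^{-k}\prod_{j=0}^{k-1}\big(\tfrac\beta2+j\big).
\]
Let $g=\sum_kb_k\wh\phi_k$. By Taylor's formula, near the origin $g$ is a bounded function plus a linear combination of the monomials $\xi^{-r}\bar\xi^{\,j}$ with $0\le j<r\le d$. There are exactly $n_0$ of these, and our conditions are that their coefficients vanish. Then $g$ is bounded, and we claim that
\begin{equation}\label{square}
-\br{A,\sigma A}=c_\beta\int|g(\xi)|^2|\xi|^{-\beta}\,d\xi\ge0 .
\end{equation}

To prove this, insert the factor $1-\chi(\xi/\eps)$ in the integral in (\ref{fourier}), with the radial cutoff $\chi$ of Section \ref{s:move}, and integrate by parts. We obtain $\int(1-\chi(\xi/\eps))|g|^2|\xi|^{-\beta}d\xi+\mathcal R(\eps)$, where the terms with a derivative on the cutoff sum to
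\[
\mathcal R(\eps)=\sum_{k,l}\eps^{2-\beta-k-l}\int\Big[\wh\phi_k\overline{\wh\phi_l}\Big](\eps\xi)\,r_{kl}(\xi)\,d\xi .
\]
Here the $r_{kl}$ are fixed smooth functions supported in $1\le|\xi|\le2$, and $r_{kl}(-\xi)=(-1)^{k+l}r_{kl}(\xi)$. Taylor's formula and this parity give
\[
\mathcal R(\eps)=\sum_{j=1}^dc_j\,\eps^{2-\beta-2j}+O(\eps^{2-\beta}).
\]
All exponents in the sum are strictly negative. On the other hand, the integrals in (\ref{fourier}) and (\ref{square}) both converge absolutely, so $\mathcal R(\eps)$ has a finite limit as $\eps\to0$. Hence every $c_j$ is zero and $\mathcal R(\eps)\to0$. This proves (\ref{square}), and with it (\ref{neg}).
\end{proof}

\section{From the finite gas to the infinite plasma}\label{s:limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x_N$ be the centers that define $\cX$, and fix $\kappa<1$ larger than $\limsup|x_N|/\sqrt N$. By Lemma \ref{lem:corr}, $\cX$ has a bounded intensity, so almost surely it has no point on a given circle. Thus for fixed $R$ the integer $X(D(x_N,R))$ converges to $R^2+Q_R$ in distribution, and by the same lemma all moments converge. Therefore Theorems \ref{thm:electro}, \ref{thm:perim} and \ref{thm:gauss} hold for discs in $\cX$. By Proposition \ref{prop:transl} with $h=0$, the process $\cX$ is stationary with intensity $1/\pi$. In particular $EQ_R=0$.

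We next bound the variance. By stationarity there is a positive measure $\mathcal S$ with $\Var\cX(f)=\int|\wh f|^2d\mathcal S$ for bounded, compactly supported $f$ (see Chapter 8 of \cite{DVJ}). Fix a smooth, compactly supported $f$ with $|\wh f|\ge1$ on $D(0,1)$. Lemma \ref{lem:corr}, applied to $f$ times a plane wave, shows that $\mathcal S(D(\xi,1))\le C$ for all $\xi$. Corollary \ref{cor:fluct}, applied to $f(\cdot/r)$, shows that
\[
\mathcal S(D(0,1/r))\le Cr^{-4}\log^2(2+r),\qquad r\ge1 .
\]
Together these give $\int|\xi|^{-3}d\mathcal S\le C$. The Fourier transform of $\ind_{D(0,R)}$ is bounded by $CR^{1/2}|\xi|^{-3/2}$, so $\Var Q_R\le CR$.

By Chebyshev's inequality, the hypothesis of Proposition \ref{prop:push} now holds for large $N$ with $m=R^2\mp C_2\sqrt R$, where $C_2$ is a constant. We apply the proposition with $Q+C_2\sqrt R$ in place of $Q$ and pass to the limit. For every $\beta>0$ this gives
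\begin{equation}\label{lowfinal}
P(\pm Q_R\ge Q)\ge e^{-CQ^2/R},\qquad\sqrt R\le Q\le cR .
\end{equation}
The choice $Q=\sqrt R$ shows that $\Var Q_R\ge cR$ for large $R$.

For $\frac12<\alpha<1$ the lower bound on the probability is (\ref{lowfinal}), and for $\beta\le2$ the upper bound is Theorem \ref{thm:gauss} with $L=4\pi R$. For $\alpha=1$ the upper bound is Theorem \ref{thm:perim} (i), and the lower bound follows from Theorem \ref{thm:electro} with $\lambda=\max(b,\lambda_0)$. For $\alpha>1$ we apply Theorem \ref{thm:electro} with $k=R^2\pm bR^\alpha$. Then $\lambda\to\infty$, so
\[
-\log P(\pm Q_R\ge bR^\alpha)\sim\beta R^4I(1\pm bR^{\alpha-2}).
\]
The stated asymptotics follow from (\ref{Iasym}) below.
\end{proof}

\section*{Appendix: Properties of $I$}

By (\ref{defI}) the function $I$ is continuous on $[0,\infty)$ and positive except at $\rho=1$. It satisfies
\begin{equation}\label{Iasym}
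I(0)=\tfrac18,\qquad I(1+y)\sim\tfrac1{12}|y|^3\quad(y\to0),\qquad I(\rho)\sim\tfrac14\rho^2\log\rho\quad(\rho\to\infty).
\end{equation}

\begin{lemma}\label{lem:energy}
Let $a>0$, $k\ge0$, $Q=|k-a|>0$ and $\cE(a,k)=a^2I(k/a)$. Then, with absolute constants,
\[
\cE(a,k)\asymp Q^2\log(1+Q/a).
\]
If $\eps\le\frac18$, $k'\ge0$, $|k'-k|\le\eps Q$ and $|a'-a|\le2\eps\min(Q,a)$, then $\cE(a',k')\le(1+C\eps)\cE(a,k)$.
\end{lemma}

\begin{proof}
The first claim follows from (\ref{Iasym}) and continuity. For the second, the integral formula for $I$ gives
\[
|\partial_a\cE|=\frac{Q^2}{4a},\qquad|\partial_k\cE|=\Big|\int_a^k\frac{k-s}{2s}\,ds\Big|\le CQ\log(1+Q/a).
\]
Along the segment from $(a,k)$ to $(a',k')$ both $a$ and $Q$ change by a factor of at most $2$. Since $\min(Q,a)/a\le C\log(1+Q/a)$, the total change of $\cE$ is at most $C\eps Q^2\log(1+Q/a)$.
\end{proof}

\end{document}
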